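\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\met}{\mathbf g}

\title{Cannon--Thurston Maps for 3-Manifolds of\\ Pinched Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct Cannon--Thurston maps for the fundamental groups of all complete orientable 3-manifolds of pinched negative curvature, provided these groups are finitely generated. Parabolics and compressible ends are allowed, and no model geometry is assumed. It follows that limit sets of surface groups, and of all freely indecomposable groups, are locally connected. In constant curvature this gives a new proof of Mj's theorem, using neither ending laminations nor the Minsky model.
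\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of Results}

Mj's paper \cite{Mj1} starts from three questions.

\smallskip
\noindent $\bullet 1$ (Cannon and Thurston \cite{CT}.) Does the orbit map of a Kleinian closed surface group extend continuously to the circle at infinity?

\smallskip
\noindent $\bullet 2$ (McMullen \cite{McM}.) Is the limit set of a finitely generated Kleinian group a continuous equivariant image of its Floyd boundary?

\smallskip
\noindent $\bullet 3$ (Mj.) Does such an extension exist for a free proper action of a hyperbolic, or relatively hyperbolic, group on a hyperbolic metric space $X$?

\smallskip
The main theorem of \cite{Mj1} answers the first question for surface groups that have no accidental parabolics and whose quotient manifold has \emph{split geometry}. The first two questions have since been settled for all Kleinian groups \cite{Mj2,Mj3}. The third has a negative answer in general, even when $X$ is a real hyperbolic space of large dimension \cite{Du,Ra}.

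We answer it for every \textbf{pinched Hadamard 3-manifold} $X$, that is, every complete simply connected Riemannian 3-manifold whose sectional curvatures lie between two negative constants. Write $\widehat X=X\cup\partial X$ and fix $o\in X$.

\medskip
\noindent\textbf{Theorem \ref{main}:} \emph{Let $G$ be a finitely generated, torsion-free, non-elementary discrete group of orientation-preserving isometries of a pinched Hadamard 3-manifold $X$.
\begin{enumerate}
\item The orbit map $g\mapsto go$ extends continuously to a map from the Floyd completion of $G$ to $\widehat X$.
\item If $G$ is hyperbolic, it extends continuously to $G\cup\partial G$.
\item Let $\rho$ realize $G$ as a geometrically finite Kleinian group, all of whose parabolic elements are parabolic on $X$, and let $o'\in\Hyp^3$. Then $\rho(g)o'\mapsto go$ extends continuously to the limit set of $\rho(G)$.
\end{enumerate}}

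\noindent\textbf{Corollary \ref{lc}:} \emph{The limit set of $G$ in $\partial X$ is locally connected in each of the following cases:
\begin{enumerate}
\item $G$ is the group of a finite area hyperbolic surface, and its peripheral elements are parabolic;
\item $G$ is freely indecomposable;
\item $G$ is the group of a pared manifold with incompressible boundary, and its paring locus is parabolic.
\end{enumerate}}

Accidental parabolics are permitted throughout. The case $X=\Hyp^3$ contains the main theorems of \cite{Mj1} and the existence theorems for Cannon--Thurston maps in \cite{Mj2,Mj3}.

\subsection{History and Present State of the Problem}

Floyd \cite{Fl} treated geometrically finite groups, and Cannon and Thurston \cite{CT} treated fibers of closed hyperbolic 3-manifolds. Bounded geometry was handled by Minsky \cite{Mi}, Mitra \cite{Mit}, Klarreich \cite{Kl} and Bowditch \cite{Bo1}, and punctured torus groups by McMullen \cite{McM}. Mj introduced split geometry in \cite{Mj1}. In \cite{Mj2} he verified it for all Kleinian surface groups, using the bi-Lipschitz model of Minsky and Brock--Canary--Minsky \cite{BCM}. In \cite{Mj3} he extended the result to all finitely generated Kleinian groups.

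The coarse arguments of \cite{Mit,Mj1} apply to any metric that has the required model geometry. For a general end, however, that geometry is obtained from the model theorem for manifolds of constant curvature. We know of no earlier existence theorem for arbitrary metrics of pinched curvature.

On the negative side, Baker and Riley \cite{BR} found a free subgroup of a hyperbolic group with no Cannon--Thurston map. Recently Dular \cite{Du} (for surface groups and free groups) and Ray \cite{Ra} (for free groups) produced such examples inside $\mathrm{Isom}(\Hyp^n)$ for some $n$. So the restriction on dimension in Theorem \ref{main} cannot be dropped.

\subsection{Scheme and Outline of the Paper}

Consider first a closed surface group, with quotient $S\times\R$, and a simple closed curve $\gamma\subset S$. The lifts of $\gamma\times\R$ are \emph{walls} separating $X$. The aim is to show that, seen from $o$, a wall over a distant lift of $\gamma$ can be taken to be small. There are three ingredients.

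\smallskip
\noindent\textbf{1) Growth.} The thick part of the union of all 1-Lipschitz surfaces in the quotient grows polynomially. In constant curvature this is essentially the Volume Growth Theorem of \cite{BCM}, which was also proved by Bowditch. We give a direct homological proof that works in variable curvature.

\smallskip
\noindent\textbf{2) Ladders.} The geodesic representatives of $\gamma$ on all these surfaces form a version of Mitra's ladder \cite{Mit}. By a theorem of Tholozan \cite{Th}, points of the ladder are joined by chains of short curves. Erasing loops gives chains that use each curve at most twice. Polynomial growth then makes their lengths summable in a metric with exponential weights, of the kind used by Floyd \cite{Fl} and Gerasimov \cite{Ge}.

\smallskip
\noindent\textbf{3) Walls.} A closed geodesic that crosses a wall must meet the convex hull of the ladder, or come close to it. This is a mod 2 form of the shrinkwrapping of Calegari--Gabai \cite{CG} and Soma \cite{So}.

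\medskip
\noindent\textbf{Outline:} Section 2 contains preliminaries. Sections 3, 4 and 5 supply the three ingredients, and Section 6 proves the theorem for closed surface groups. Section 7 extends it to incompressible boundary, using the electro-ambient paths of \cite{Kl,Mj1}. Section 8 treats compressible boundary, using Canary's branching trick \cite{Ca}. Section 9 lists what is left open.

\section{Preliminaries}

\subsection{Pinched Hadamard Manifolds}

All metrics are scaled to have curvature at most $-1$, so geodesic triangles are $1$-thin. Put $(p|q)_z=d(z,[p,q])$. Then
\begin{equation}\label{thin}
(p|r)_z\ \ge\ \min\{(p|q)_z,(q|r)_z\}-1 .
\end{equation}
An isometry $c$ \textbf{moves} $z$ by $d(z,cz)$. This is a convex function of $z$.

A statement of the form ``if $A$ is near $B$, then $A'$ is near $B'$'' means that each bound on the first distance gives a bound on the second. The new bound depends only on the old one and on the data fixed in that section.

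Let $S$ be a closed orientable surface of genus at least two. Let $\Gamma=\pi_1(S)$ act freely and properly on a pinched Hadamard manifold $Z$. A point is \textbf{$\epsilon$-thick} if every nontrivial element of $\Gamma$ moves it by at least $\epsilon$. By the Margulis lemma there is $\mu>0$ such that the elements moving a given point by less than $\mu$ generate a cyclic group.

\begin{lemma}\label{marg}
\begin{enumerate}
\item Given $\epsilon$ and $D$, there is $\epsilon'>0$ with the following property. If $c\ne1$ moves $z$ by less than $\epsilon'$, then each point within $D$ of $z$ is moved less than $\epsilon$ by a nontrivial power of $c$. In particular, points within $D$ of an $\epsilon$-thick point are $\epsilon'$-thick.
\item Given $L$, there is $\epsilon'>0$ with the following property. If $c\neq1$ moves $z$ by less than $\epsilon'$, then every element moving $z$ by at most $L$ commutes with $c$.
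\item Given $L$, the nontrivial elements moving a point by at most $L$ lie in a bounded number of maximal cyclic subgroups.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the lower curvature bound, there is $M$ such that any $M+1$ points in a ball of radius $2D+1$ include two at distance less than $\epsilon$. Take $\epsilon'=1/M$. For $z'$ within $D$ of $z$, apply this to $z',cz',\dots,c^Mz'$.

(2) Suppose $u$ moves $z$ by at most $L$. By (1), for small $\epsilon'$ a nontrivial power of $ucu^{-1}$ moves $z$ by less than $\mu$, and so commutes with $c$. In a surface group this forces $u$ to commute with $c$.

(3) Use packing at $\epsilon'$-thick points, and (2) at all others.
\end{proof}

\begin{lemma}\label{seg}
Given $L,\epsilon>0$, there is $D$ with the following property. Suppose an isometry $c$ moves $p$ and $p'$ by at most $L$, and moves $q\in[p,p']$ by at least $\epsilon$. Then either
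\begin{enumerate}
\item[(a)] $q$ is within $D$ of $p$ or $p'$, or
\item[(b)] $c$ is loxodromic, and there are integers $j,j'$ with $jj'\le0$, $d(c^jq,p)\le D$ and $d(c^{j'}q,p')\le D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=\{z:d(z,cz)\le\epsilon/2\}$ if this set is non-empty. Otherwise $c$ is loxodromic, and we let $V$ be its axis. In either case $V$ is convex and $c$-invariant. If $p\notin V$, its projection to $V$ is moved by at least $\epsilon/2$, so comparison with $\Hyp^2$ gives $d(p,cp)\ge 2d(p,V)-\mathrm{const}(\epsilon)$. Hence $p$, and likewise $p'$, is at bounded distance from $V$.

Outside bounded neighborhoods of its ends, $[p,p']$ therefore lies within $\epsilon/8$ of $V$. In the first case such points are moved by at most $3\epsilon/4$, which gives (a). In the second case $[p,p']$ follows the axis, along which $c$ translates by an amount between $\epsilon/2$ and $L$. This gives (b).
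\end{proof}

\begin{lemma}\label{axes}
Let a group $H$ act properly and non-elementarily on two pinched Hadamard manifolds $Z_1,Z_2$, with base points $o_1,o_2$. There is $C$ with the following property. For all $a,b\in H$ there is $u\in H$, loxodromic on both spaces, whose axis in $Z_i$ passes within $C$ of $ao_i$ and of $bo_i$.
\end{lemma}

\begin{proof}
We may take $a=1$. It suffices to show that every sequence $b_n\to\infty$ in $H$ has a subsequence for which one constant works. (This also provides an element that is loxodromic on both spaces, which serves for any finite set of $b$'s.)

Pass to a subsequence with $b_n^{\pm1}o_i\to p_i^\pm\in\partial Z_i$. Stabilizers of boundary points have infinite index, and a group is not a finite union of cosets of subgroups of infinite index. So there is $s\in H$ with $s^{-1}p_i^-\ne p_i^+$ for $i=1,2$. Put $u_n=b_ns$. Then $d(o_i,u_no_i)\to\infty$, while $(u_no_i|u_n^{-1}o_i)_{o_i}$ stays bounded. For large $n$, therefore, $u_n$ is loxodromic with axis at bounded distance from $o_i$. The axis is then also at bounded distance from $u_no_i$ and $b_no_i$.
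\end{proof}

\begin{lemma}\label{sides}
Let $\ell$ be a geodesic line with $d(z,\ell)<T-2$. Let $p_0,\dots,p_m$ be points with $(p_j|p_{j+1})_z\ge T$ for all $j$. Suppose that for each $j$ there is $w_j\in\ell$ with $(p_j|w_j)_z\ge T$. Then $(p_0|p_m)_z\ge T-2$.
\end{lemma}

\begin{proof}
By (\ref{thin}), $(w_j|w_{j+1})_z\ge T-2$. So all the $w_j$ lie on one side of the point of $\ell$ nearest to $z$. Hence $(w_0|w_m)_z=\min\{d(z,w_0),d(z,w_m)\}\ge T$. Apply (\ref{thin}) twice more.
\end{proof}

\subsection{The Geometrically Finite Model}

Let $X$ and $G$ be as in Theorem \ref{main}, and put $N=X/G$. If $N$ is compact, the orbit map is a quasi-isometry and the theorem is standard. We assume from now on that $N$ is not compact. We use the following known results.

\smallskip
\noindent\textbf{(T) Tameness.} A complete 3-manifold of pinched negative curvature with finitely generated fundamental group is the interior of a compact manifold. This is due to Agol \cite{Ag}, who treats pinched curvature with hyperbolic cusps, and to Calegari and Gabai \cite{CG}. For pinched curvature in general see Bowditch \cite{Bo2}. We apply it only to $N$.

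\smallskip
\noindent\textbf{(H) Hyperbolization} (Thurston; see \cite{Mo}). Let $M$ be a compact orientable irreducible 3-manifold with non-empty boundary. Suppose $\pi_1(M)$ is not virtually abelian, and every $\ZZ^2$ subgroup is conjugate into a boundary torus. Then the interior of $M$ has a geometrically finite hyperbolic structure in which every parabolic lies in a $\ZZ^2$ subgroup. If some boundary component is not a torus, then every finitely generated subgroup is also geometrically finite, and so has tame quotient.

\smallskip
\noindent\textbf{(F) Floyd's theorem} \cite{Fl}. The Floyd completion of a group is the completion of its Cayley graph after edges at distance $n$ from the identity are given length $(n+1)^{-2}$. The orbit map of a geometrically finite Kleinian group extends continuously to this completion. The extension is injective on the boundary, except that it identifies the limits of $\alpha^n$ and $\alpha^{-n}$ for each rank one parabolic $\alpha$.

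\smallskip
By (T) we may write $N=M\cup(\partial M\times[0,\infty))$ with $M$ compact. A $\ZZ^2$ subgroup of $G$ is parabolic on $X$. It is therefore carried by tori of arbitrarily small diameter, which leave every compact set, and so it is peripheral. Thus (H) applies.

We identify $N$ with $Y/G$, where $Y=\Hyp^3$ carries the action given by (H). Then $X$ and $Y$ are equivariantly homeomorphic. Let $o'\in Y$ correspond to $o$.

\medskip
\noindent\textbf{Definition:} A subgroup $H\le G$ is \textbf{controlled} if, for $a,b\in H$ and $g\in G$,
\[
go\text{ near }[ao,bo]\subset X\quad\Longrightarrow\quad go'\text{ near }[ao',bo']\subset Y .
\]

If $H$ is controlled and $F\subset G$ is finite, the same implication holds for all pairs $a,b\in G$ with $a^{-1}b\in FHF$.

Our goal is to prove that $G$ itself is controlled. Taking $g=1$, this says that sequences of $Y$-geodesics $[a_no',b_no']$ leaving every compact set give $X$-geodesics leaving every compact set. That is Mitra's criterion \cite[Lemma 2.1]{Mj1} for the map $go'\mapsto go$ to extend continuously to the limit set in $\partial Y$.

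\begin{lemma}\label{cusp}
Let $P\le G$ be isomorphic to $\ZZ^2$, let $a,b\in P$, and let $g\in G$. If $go$ is near $[ao,bo]$, then it is near $ao$ or $bo$. In particular, $P$ is controlled.
\end{lemma}

\begin{proof}
Fix $1\neq c\in P$. It moves all points of $Po$ equally, and it moves points near $Go$ by a definite amount. Since $c$ is parabolic, case (a) of Lemma \ref{seg} holds.
\end{proof}

\subsection{Lipschitz Surfaces}

For $\tau$ in the Teichm\"uller space of $S$, let $\Hyp^2_\tau$ be the hyperbolic plane with the corresponding action of $\pi_1(S)$. Suppose $\pi_1(S)$ acts isometrically on $Z$. A \textbf{Lipschitz surface} is an equivariant map $h:\Hyp^2_\tau\to Z$ with Lipschitz constant less than $1$. We use the same letter for the map of quotients.

\begin{theorem}[Deroin--Tholozan \cite{DT}; Tholozan {\cite[Theorem 1]{Th}}]\label{dom}
Let $\pi_1(S)$ act by isometries on a complete simply connected Riemannian manifold of curvature at most $-2$. The set $\DD$ of those $\tau$ that admit a Lipschitz surface is homeomorphic to Teichm\"uller space. In particular, it is non-empty and connected.
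\end{theorem}

No discreteness is assumed here. The exceptional case in \cite{DT,Th} requires a totally geodesic plane of curvature $-1$, which our curvature bound excludes.

Let $\Sigma$ be a hyperbolic structure on $S$, and let $\eta$ be less than the Margulis constant of $\Hyp^2$. The \textbf{$\eta$-collar} of a closed geodesic $c$ of length less than $\eta$ is the annulus of points at which $c$ is represented by a loop of length less than $\eta$. The complement of these collars is the $\eta$-thick part of $\Sigma$. It has a bounded number of components, each of bounded diameter. Each of its points is moved a bounded amount by two non-commuting elements. These bounds depend only on $\eta$ and $S$.

\section{Polynomial Growth of the Thick Part}

In this section $\Gamma=\pi_1(S)$ acts freely and properly on a pinched Hadamard 3-manifold $Z$ of curvature at most $-2$. Put $N_\Gamma=Z/\Gamma$. Let $\xi$ be the number of curves in a pants decomposition of $S$.

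\begin{theorem}\label{growth}
Given $\epsilon>0$, there is $K$ with the following property. Let $z\in N_\Gamma$ and $n\ge1$. Let $z_1,\dots,z_m\in N_\Gamma$ be points at mutual distance at least $1$. Suppose each $z_i$ lies on a Lipschitz surface, and is joined to $z$ by a path $\beta_i$ of length at most $n$ consisting of $\epsilon$-thick points. Then $m\le Kn^{\xi+1}$.
\end{theorem}

\begin{proof}
Write $z_i=h_i(y_i)$, where $h_i:\Sigma_i\to N_\Gamma$ is a Lipschitz surface. Choose $\eta_1<\epsilon$ below the Margulis constants of $Z$ and $\Hyp^2$. By Lemma \ref{marg}(2), we may choose $\eta_2<\eta_1$ so that every Lipschitz surface maps its $\eta_1$-thick part to $\eta_2$-thick points. Call a curve \emph{pinched} on $\Sigma_i$ if its length there is less than $\eta_2$.

Let $F_k$ be the supremum of $m$ over all configurations as in the statement for which some $k$-component multicurve $C$ is pinched on every $\Sigma_i$. Then $F_{\xi+1}=0$. So it suffices to prove
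\begin{equation}\label{rec}
F_k\le K_1n(1+F_{k+1}),
\end{equation}
with $K_1$ independent of $z$ and $n$.

Fix such a configuration. Let $A_i$ be the component containing $y_i$ of the complement in $\Sigma_i$ of the $\eta_2$-collars of $C$. Define $A_i'\subset A_i$ in the same way using the $\eta_1$-collars of $C$. This makes sense because $z_i$ is $\epsilon$-thick. At the cost of dividing $m$ by a constant, we may assume that all the $A_i$ correspond to the same component $Q$ of $S\setminus C$.

\medskip
\noindent\textbf{Step 1: Many of the sets $h_i(A_i)$ are disjoint.}
Fix $i$, and suppose $y\in A_j$ has $d(h_j(y),h_i(\Sigma_i))\le1$. Let $D$ bound the diameters of the components of $\eta_2$-thick parts. Travel from $y$ to $y_j$ inside $A_j$. Either $y$ and $y_j$ lie in the same thick component, or $y$ is within $D$ of the $\eta_2$-collar of a pinched curve not in $C$. So one of the following holds:
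\begin{enumerate}
\item[(a)] $d(z_j,h_i(\Sigma_i))\le D+1$;
\item[(b)] some curve $c\notin C$ is pinched on $\Sigma_j$, and is represented by a loop of length at most $2D+3$ through a point of $h_i(\Sigma_i)$.
\end{enumerate}

In case (a), Lemma \ref{marg}(1) shows that $z_j$ is within $D+1$ of the image of the $\epsilon'$-thick part of $\Sigma_i$, for a fixed $\epsilon'$. That image is covered by boundedly many unit balls. So (a) holds for boundedly many $j$.

In case (b) there are boundedly many possibilities for $c$. Indeed, on the image of a sufficiently thin collar of $\Sigma_i$, Lemma \ref{marg}(2) forces $c$ to be its core. The rest of $\Sigma_i$ is covered by boundedly many unit balls, to which Lemma \ref{marg}(3) applies. Each possible $c$ accounts for at most $F_{k+1}$ indices $j$, because $C\cup c$ is pinched on $\Sigma_j$.

A directed graph with $m$ vertices and out-degrees at most $e$ has an independent set of size at least $m/(2e+1)$. So there are at least $m/K_2(1+F_{k+1})$ indices for which the sets $h_i(A_i)$ are at mutual distance greater than $1$. Here $K_2$ is a constant. We discard the other indices.

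\medskip
\noindent\textbf{Step 2: Among any three indices there are $a\ne b$ such that $\beta_a$ meets $h_b(A_b)$.}
Homology has coefficients in $\ZZ/2$. For $\eta\in\{\eta_1,\eta_2\}$, let $V_\eta\subset N_\Gamma$ be the union over $c\in C$ of the images of the non-empty convex sets $\{x\in Z:d(x,cx)<\eta\}$. By the Margulis lemma these images are disjoint, and each is homotopy equivalent to its curve $c$. Hence
\[
H_2(N_\Gamma,V_{\eta_2})\cong H_2(N_\Gamma,V_{\eta_1})\cong H_2(S,C).
\]
Each $h_i|A_i$ has boundary in $V_{\eta_2}$ and represents the non-zero class $[Q]$. It represents the same class for all $i$ because geodesic homotopies preserve convex sets.

The complement of $V_{\eta_1}$ is a 3-manifold with boundary. By Poincar\'e--Lefschetz duality it contains a loop or a proper line $\ell$ whose intersection number with $[Q]$ is odd. Note two facts:
\begin{itemize}
\item $\ell$ meets $h_i(A_i)$ only in $h_i(A_i')$, since $A_i\setminus A_i'$ maps into $V_{\eta_1}$.
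\item The connected set $\beta_i\cup h_i(A_i')$ misses $V_{\eta_2}$. For $\beta_i$ and the $\eta_1$-thick part of $A'_i$, this follows from the choice of $\eta_1,\eta_2$. For the collars of curves not in $C$, it follows from the Margulis lemma.
\end{itemize}

Suppose the claim fails for the indices $1,2,3$. Cut $\ell$ at finitely many points of the three sets $h_a(A_a')$, so that each resulting arc meets only the one or two sets containing its endpoints. Join each cut point on $h_a(A'_a)$ to $z$ inside $h_a(A_a')\cup\beta_a$. This expresses $\ell$ as a sum of loops and at most one proper line. All of them lie outside $V_{\eta_2}$, and each misses one of $h_1(A_1),h_2(A_2),h_3(A_3)$. So each has zero intersection number with $[Q]$. This contradicts the choice of $\ell$.

\medskip
\noindent\textbf{Step 3: Counting.}
Each $\beta_a$ meets at most $n+1$ of the sets $h_b(A_b)$. If more than $2(2n+3)$ indices survived Step 1, the bound on independent sets would give three indices violating Step 2. This proves (\ref{rec}).
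\end{proof}

\section{Construction of Ladders and Chains}

\subsection{The Ladder}

In this section $Z$ is a pinched Hadamard 3-manifold of curvature at most $-2$, with base point $o$. Let $G_1$ be a discrete group of orientation-preserving isometries of $Z$, possibly with torsion. Let $\Gamma=\pi_1(S)$ be a subgroup of $G_1$. We assume the following condition, which is trivial when $G_1=\Gamma$.

\medskip
\noindent\textbf{(W)} For any two non-commuting $u,v\in G_1$, the set of $g\in G_1$ with $gug^{-1},gvg^{-1}\in\Gamma$ is a finite union of cosets $\Gamma g$.

\begin{lemma}\label{width}
Suppose $Z/G_1$ has an end with a non-singular product neighborhood $S\times[0,\infty)$, and $\pi_1(S)$ injects into $G_1$ with image $\Gamma$. Then (W) holds.
\end{lemma}

\begin{proof}
Suppose there are three such cosets. Then $J=\langle u,v\rangle$ is free of rank two and preserves three distinct lifts of $S\times(0,\infty)$. Remove these lifts from $Z$ and divide by $J$. The result is an orientable 3-manifold with fundamental group $J$, and it has three boundary components each carrying $J$.

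Choose a compact core of each of these boundary components. By \cite{McC}, there is a compact core of the 3-manifold whose boundary contains these three subsurfaces. Its first Betti number is $2$, so its boundary has total genus at most $2$. Such a surface cannot contain three disjoint $\pi_1$-injective subsurfaces of Euler characteristic $-1$.
\end{proof}

Fix a Lipschitz surface $f:\Hyp^2_{\tau_0}\to Z$. Fix also $\gamma\in\Gamma$ representing a simple closed curve, and let $\gamma_\tau\subset\Hyp^2_\tau$ be its axis. For a Lipschitz surface $h:\Hyp^2_\tau\to Z$, put $\lambda_h=h(\gamma_\tau)$. The \textbf{ladder} of $\gamma$ is
\[
\LL=\bigcup_h\lambda_h ,
\]
where the union is over all Lipschitz surfaces.

The orbit $G_1o$ is uniformly thick for $\Gamma$, because $G_1$ is discrete. Also, points of $\Hyp^2_{\tau_0}$ whose images under $f$ are near each other are themselves near each other, because $\Gamma$ acts cocompactly on $\Hyp^2_{\tau_0}$ and properly on $Z$.

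\begin{lemma}\label{pos}
Let $g\in G_1$. If $go$ is near $\LL$, then $go$ is near $\lambda_f$.
\end{lemma}

\begin{proof}
Let $go$ be near $h(y)$, where $y\in\gamma_\tau$. Then $h(y)$, and hence $y$, is uniformly thick.

We claim there are non-commuting $u,v\in\Gamma$ that move $y$ a bounded amount and whose axes cross $\gamma_\tau$. Indeed, hyperbolic structures on $S$ with a uniformly thick framed base point form a relatively compact set in the geometric topology, and all their limits have finite area. A lattice contains two non-commuting elements whose axes cross a given line, and this persists for nearby groups.

Now $u$ and $v$ move $go$ a bounded amount, so $g^{-1}ug$ and $g^{-1}vg$ lie in a finite subset of $G_1$. By (W), $g=kg_0$ with $k\in\Gamma$ and $g_0$ in a finite set. Hence $k^{-1}uk$ and $k^{-1}vk$ lie in a finite subset of $\Gamma$.

The line $k^{-1}\gamma_{\tau_0}$ crosses the axes of both these elements. So on each side of it lie two distinct points from a fixed finite subset of the circle at infinity. It therefore meets a fixed compact set. Thus $\lambda_f$ passes near $ko$, and hence near $go$.
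\end{proof}

\begin{lemma}\label{rung}
Fix $L$. Suppose $p,p'\in\LL$ are both moved at most $L$ by some $1\neq c\in\Gamma$. If $go$ is near $[p,p']$, then $go$ is near $\lambda_f$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{seg} to a point of $[p,p']$ near $go$. In case (a) we are done by Lemma \ref{pos}.

In case (b), the points $c^jgo$ and $c^{j'}go$ are near $p$ and $p'$. By Lemma \ref{pos} they are near $f(w)$ and $f(w')$ for some $w,w'\in\gamma_{\tau_0}$. It follows that $c$ moves $w$ a bounded amount, and that $c^{j'-j}w$ is near $w'$. So $w$ and $w'$ are near the axis of $c$ in $\Hyp^2_{\tau_0}$. Since $jj'\le0$, the point $c^{-j}w$ lies near the part of that axis between them. By convexity it is near $\gamma_{\tau_0}$. Finally, $f(c^{-j}w)$ is near $go$.
\end{proof}

\subsection{Chains of Short Curves}

\begin{lemma}\label{chain}
There is $L$ with the following property. For all $p\in\lambda_f$ and $p'\in\LL$, there are primitive elements $c_0,\dots,c_m\in\Gamma$ and points $p=p_0,p_1,\dots,p_{m+1}=p'$ of $\LL$ such that:
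\begin{enumerate}
\item $c_i$ moves $p_i$ and $p_{i+1}$ by at most $L$;
\item $c_{i-1}$ and $c_i$ do not commute;
\item each conjugacy class of subgroups occurs at most twice among the $\langle c_i\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $B$ greater than both the Bers constant of $S$ and the length of $\gamma$ in $\tau_0$. Call a multicurve \emph{short} in $\tau$ if each of its components has length less than $B$. Every $\tau$ has a short pants decomposition.

We identify a lift of a simple closed geodesic with a generator of its stabilizer. Whether two lifts cross does not depend on $\tau$. Neither does the order in which two disjoint lifts cross $\gamma_\tau$.

Let $x\in\gamma_{\tau_0}$ be a point lying on no other lift of a simple closed geodesic. For each simple closed curve that crosses $\gamma$, take the last lift crossing $\gamma_{\tau_0}$ before $x$ and the first lift crossing it after $x$. These lifts, together with $\gamma$, are the vertices of a graph $\mathcal C_x$. Join two distinct vertices by an edge if, for some $\tau\in\DD$, both move some point of $\gamma_\tau$ by at most $L$. The constant $L\ge B+2$ is chosen in Step 1.

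Let $P$ be a pants decomposition not containing $\gamma$. In $\tau_0$, the point $x$ lies between two consecutive lifts of curves of $P$. Both are vertices of $\mathcal C_x$, and we call them the \emph{gap curves} of $P$. For any $\tau$, the \emph{gap} of $P$ is the closed segment of $\gamma_\tau$ between them.

\medskip
\noindent\textbf{Step 1: If $P$ is short in $\tau$, then each point of its gap is moved at most $L$ by one of the gap curves.}
The gap projects to a simple arc in a pair of pants. There are only six classes of essential simple arcs in a pair of pants. A pair of pants with short boundary has standard generators represented by loops of bounded length at a common point. So some $y_0\in\Hyp^2_\tau$ is moved a bounded amount by both gap curves.

Each endpoint of the gap is moved less than $B$ by the gap curve through it. By convexity, that curve moves the whole segment from the endpoint to $y_0$ a bounded amount. The gap lies within distance $1$ of the union of these two segments. This proves Step 1, with $L$ depending only on $B$.

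The gap is connected, so the two gap curves are adjacent in $\mathcal C_x$ whenever $P$ is short in some $\tau\in\DD$.

\medskip
\noindent\textbf{Step 2: Each $\tau\in\DD$ determines a component of $\mathcal C_x$.}
If $\gamma$ is short in $\tau$, take the component of $\gamma$. It contains the gap curves of every short $P$ not containing $\gamma$, as one sees at the points where they cross $\gamma_\tau$.

Otherwise, take the component containing the gap curves of a short $P$. We check that another short decomposition $P'$ gives the same component. If the two gaps meet, this follows from Step 1. If not, suppose the gap of $P$ comes first along $\gamma_\tau$. Let $c$ be the later gap curve of $P$, and $c'$ the earlier gap curve of $P'$. Then $c$ precedes $c'$ in $\tau$, whereas $c'$ precedes $c$ in $\tau_0$. So $c$ and $c'$ cross, and they form a triangle with $\gamma_\tau$. Some point on the side in $\gamma_\tau$ is within $1$ of both other sides. Hence $c$ and $c'$ are adjacent.

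\medskip
\noindent\textbf{Step 3: Conclusion.}
Shortness is an open condition, so the component in Step 2 is locally constant in $\tau$. By Theorem \ref{dom}, $\DD$ is connected. So the component is always that of $\gamma$, since this is true at $\tau_0$.

Write $p'=h(y)$ with $y\in\gamma_\tau$. If $\gamma$ is short in $\tau$, take $m=0$ and $c_0=\gamma$. Otherwise, take $P$ short in $\tau$, and choose $x$ so that $y$ lies in the gap of $P$. One gap curve $c$ moves $y$ by at most $L$. Take an \emph{embedded} path $\gamma=c_0,\dots,c_m=c$ in $\mathcal C_x$.

The edge from $c_{i-1}$ to $c_i$ comes from a point of $\gamma_{\tau_i}$, for some $\tau_i\in\DD$. Let $p_i$ be the image of that point under a Lipschitz surface. Then (1) holds. Properties (2) and (3) hold because the vertices $c_i$ are distinct lifts, and $\mathcal C_x$ contains at most two lifts of each curve.
\end{proof}

\subsection{Control of Ladders}

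\begin{theorem}\label{ladder}
Let $p\in\lambda_f$, $p'\in\LL$ and $g\in G_1$. If $go$ is near $[p,p']$, then $go$ is near $\lambda_f$.
\end{theorem}

\begin{proof}
Put $z=go$, suppose $(p|p')_z\le R$, and take a chain as in Lemma \ref{chain}. By Lemma \ref{rung}, it is enough to show that $z$ is near one of the segments $[p_i,p_{i+1}]$. By (\ref{thin}), we may assume that $m\geq 1$ and $(p_0|p_m)_z\le R+1$.

\medskip
\noindent\textbf{Step 1: Removing the thin part.}
For primitive $c\in\Gamma$, let $U_c$ be the set of points moved less than $\epsilon_0$ by some nontrivial power of $c$. If non-empty, $U_c$ is star-shaped about the axis or the parabolic fixed point of $c$. Hence it is $2$-quasiconvex. Let $T_c$ be the open $10$-neighborhood of $U_c$, and put $Z_0=Z\setminus\bigcup T_c$. Points of $Z_0$ are $\epsilon_0$-thick.

By Lemma \ref{marg}, we can choose $\epsilon_0$, depending on $R$, so that the distinct sets $T_c$ have disjoint closures, and so that $Z_0$ contains
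\begin{itemize}
\item the $(R+1)$-neighborhood of $G_1o$,
\item the image of $f$, and
\item every point moved at most $L$ by two non-commuting elements of $\Gamma$.
\end{itemize}
In particular $p_0,\dots,p_m\in Z_0$.

For $q\in Z_0$, let $d_0(q)\in[0,\infty]$ be the least number of jumps needed to reach $q$ from $z$, where each jump has length at most $21$ and ends in $Z_0$. For $a,b\in Z_0$ put
\[
\langle a,b\rangle=\min\{d_0(q):q\in[a,b]\cap Z_0\}.
\]
Then $\langle p_0,p_m\rangle\le R+2$.

\medskip
\noindent\textbf{Step 2: For $a,b,e\in Z_0$ we have $\langle a,e\rangle\ge\min\{\langle a,b\rangle,\langle b,e\rangle\}-1$.}
Let $q\in[a,e]\cap Z_0$. It is within $1$ of a point $q'$ on another side of the triangle, say $[a,b]$. It suffices to find a point of $[a,b]\cap Z_0$ within $20$ of $q'$.

If there is none, then the subsegment of $[a,b]$ of length $40$ centered at $q'$ exists and lies in a single $T_c$. Its endpoints are within $10$ of $U_c$. By thinness of quadrilaterals and quasiconvexity, $d(q',U_c)\le4$. But $d(q',U_c)\ge d(q,U_c)-1\geq 9$, a contradiction.

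\medskip
\noindent\textbf{Step 3: The chain inequality.}
Put $\theta(a,b)=2^{-\langle a,b\rangle/2}$. We claim that
\begin{equation}\label{frink}
\theta(p_0,p_m)\le2\sum_{i=0}^{m-1}\theta(p_i,p_{i+1}).
\end{equation}
The proof is Frink's standard induction on $m$. Let $s$ be the sum. Choose $j$ so that the terms before the $j$th, and the terms after it, each add up to at most $s/2$. By induction, $\theta(p_0,p_j)$, $\theta(p_j,p_{j+1})$ and $\theta(p_{j+1},p_m)$ are all at most $s$ (omit the first or last if its two points coincide in the chain). Two applications of Step 2 give $\theta(p_0,p_m)\le2s$.

\medskip
\noindent\textbf{Step 4: Counting.}
Suppose $i<m$ and $\langle p_i,p_{i+1}\rangle\le n$, and let $q\in[p_i,p_{i+1}]\cap Z_0$ realize the minimum. By Lemma \ref{seg}, the image of $q$ in $N_\Gamma=Z/\Gamma$ is within a bounded distance $D$ of the image $\bar p$ of $p_i$ or of $p_{i+1}$. The point $\bar p$ has three properties:
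\begin{itemize}
\item It lies on a Lipschitz surface.
\item It is joined to the image of $z$ by a path of length at most $21n+D$. This path is uniformly thick, by Lemma \ref{marg}(1).
\item It lies on a loop of length at most $L$ representing $c_i$.
\end{itemize}
By Theorem \ref{growth}, the points with the first two properties are covered by $O((n+1)^{\xi+1})$ unit balls. By Lemmas \ref{marg}(3) and \ref{chain}(3), each ball accounts for boundedly many indices $i$. So at most $K_3(n+1)^{\xi+1}$ indices have $\langle p_i,p_{i+1}\rangle\le n$, where $K_3$ is independent of $g$, $p$ and $p'$.

Choose $n_1$ so that
\[
2K_3\sum_{n\ge n_1}(n+1)^{\xi+1}2^{-n/2}<2^{-(R+2)/2}.
\]
By (\ref{frink}), some $i$ has $\langle p_i,p_{i+1}\rangle<n_1$. For that $i$, the segment $[p_i,p_{i+1}]$ passes within $21n_1$ of $z$.
\end{proof}

\section{Construction of Walls}

\subsection{Cone Metrics}

If $\Delta$ is an embedded link in a 3-manifold $N'$, let $(N',\Delta)$ denote the orbifold with cone angle $\pi$ along $\Delta$. The next lemma adapts constructions of Canary \cite{Ca} and Gromov--Thurston \cite{GT}.

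\begin{lemma}\label{cone}
Let $(N',\met)$ be a complete orientable 3-manifold of curvature at most $-\kappa^2$.
\begin{enumerate}
\item Consider a finite collection of primitive closed geodesics, some of which form an embedded link $\Delta$. After arbitrarily $C^2$-small perturbations of the metric on a compact set and of the curves, the whole collection becomes an embedded geodesic link. The link $\Delta$ is unchanged.
\item Let $\Delta$ be an embedded geodesic link. Then $(N',\Delta)$ has a smooth orbifold metric of curvature at most $-\kappa^2/2$. It is $3$-bi-Lipschitz to $\met$, and equals $\met$ outside a small neighborhood of $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There are finitely many crossing points, and no two strands are tangent. Near each crossing, replace the strands not in $\Delta$ by nearby geodesic segments, so that all strands become disjoint. Reconnect them along short intervals away from all other strands.

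The geodesic curvature vector $k$ of the new curves is $C^\infty$-small and supported in these intervals. Choose a $C^\infty$-small function $\phi$, supported near the intervals, with $\phi=0$ and $\nabla\phi=k$ along the curves. The curves are geodesics for $e^{2\phi}\met$.

(2) Scale so that $\kappa=1$. In Fermi coordinates about $\Delta$, let
\[
\met_1=dr^2+\sinh^2r\,d\vartheta^2+\cosh^2r\,dt^2 .
\]
This is rotationally invariant, hence well defined around each component. It has the same 1-jet as $\met$ along $\Delta$.

For small $\eta$, choose a cut-off function $\chi(r)$ equal to $1$ near $0$ and to $0$ for $r\ge\eta$, with $|r\chi'|\le\eta$ and $|r^2\chi''|\le\eta$. Since $\met-\met_1=O(r^2)$, the 2-jet of $(1-\chi)\met+\chi\met_1$ is within $O(\eta)$ of the corresponding convex combination of 2-jets. For a fixed 1-jet, curvature is affine in the second derivatives. So the new metric has curvature at most $-1+O(\eta)$. It equals $\met_1$ on some tube $r\le r_0$.

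Let $\psi$ be a cut-off function equal to $1$ on $[0,r_0/2]$ and to $0$ near $r_0$. For small $s>0$, let $\varphi$ be obtained by smoothing the convex corner of
\[
\max\{\tfrac12\sinh r,\ \sinh(r-s\psi(r))\}.
\]
For $s$ small enough we have $\varphi''\ge\frac12\varphi$ and $\varphi'\tanh r\ge\frac12\varphi$. Replace $\sinh r$ by $\varphi$ in the tube. The sectional curvatures there are convex combinations of $-1$, $-\varphi''/\varphi$ and $-\varphi'\tanh r/\varphi$, and so are at most $-1/2$. Near $r=0$ the metric is the quotient of a hyperbolic tube by a half turn. Lengths have changed by a factor less than $3$.
\end{proof}

A complete negatively curved orbifold is developable, and its universal cover is a Hadamard manifold \cite[III.$\mathcal G$.2.15]{BH}. From now on we scale $X$ to have curvature at most $-10^4$.

\subsection{Crossing a Wall}

We use walls of two types. In both, a subgroup $H\le G$ is given, and the wall is a properly embedded plane in $X$.

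\smallskip
\noindent\textbf{Type I.} Here $H=\Gamma$ is a closed surface group satisfying (W) in $G$, and $X/\Gamma\cong S\times\R$. Put $Z=X$, $G_1=G$ and $\Delta=\emptyset$. A wall is a lift of $\gamma\times\R$, for a simple closed curve $\gamma$. Its \textbf{base} is the corresponding translate of $\lambda_f$.

\smallskip
\noindent\textbf{Type II.} Here $H=G$. Let $D\subset M$ be a compressing disc, with boundary $\gamma$ on a component $S$ of $\partial M$. A wall is a lift of $D\cup(\gamma\times[0,\infty))$, and its \textbf{base} is the lift of $D$.

For this type we assume given an embedded geodesic link $\Delta$ in the interior of $M$, such that $\Gamma=\pi_1(S)$ injects into the orbifold group $G_1=\pi_1(N,\Delta)$. Let $Z$ be the universal cover of $(N,\Delta)$ with the metric of Lemma \ref{cone}(2). It is pinched, because the metric has changed only on a compact set. Condition (W) holds by Lemma \ref{width}. Choose the base point of $Z$ over $o\in X$, and denote it by $o$ as well.

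\smallskip
An element $u\in H$ that is loxodromic on $X$ \textbf{crosses} a wall if $u^no$ and $u^{-n}o$ lie on opposite sides of it for all large $n$.

\begin{prop}\label{wall}
Fix an $H$-orbit of walls of either type. For each $T$ there is $T'$ with the following property. Suppose that $z\in Go$ is at distance at least $T'$ from the base of one of these walls, that $x$ lies in this base, and that $u$ crosses the wall. Then some point $w$ on the axis of $u$ satisfies $(x|w)_z\ge T$.
\end{prop}

\begin{proof}
We may translate the wall by $H$, and so take it to be a fixed one. Put $N'=X/H$. Let $\sigma$ be the primitive closed geodesic of $N'$ covered by the axis of $u$.

Apply Lemma \ref{cone} to $\Delta\cup\sigma$, starting from the original metric of $N'$. We get a curve $\sigma'$ within distance $1$ of $\sigma$, and a negatively curved metric on the orbifold $(N',\Delta\cup\sigma')$. (If $\sigma\subset\Delta$, take $\sigma'=\sigma$.) Let $Z'$ be its universal cover. The curvature of $Z'$ is at most $-4000$, and the natural map $Z'\to Z$ is $10$-Lipschitz. Let $\ell\subset X$ be the lift of $\sigma'$ that follows the axis of $u$.

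\medskip
\noindent\textbf{Step 1: Changing the wall.}
Consider an end $S\times[0,\infty)$ along which the wall runs. There are two such ends for type I, and one for type II. Choose $t$ so that $S\times[t,\infty)$ misses $\sigma'$.

The surface $S\times\{t\}$ defines an action of $\pi_1(S)$ on $Z'$, and an equivariant map from its universal cover to $Z'$. Apply Theorem \ref{dom} to $Z'$ with its lengths multiplied by $10$. We obtain an equivariant map $h':\Hyp^2_\tau\to Z'$ with Lipschitz constant less than $1/10$. Its projection $h$ to $Z$ is a Lipschitz surface for $\Gamma$.

Replace the annulus $\gamma\times[0,t]$ by the concatenation of the projections to $N'$ of three $\langle\gamma\rangle$-equivariant homotopies:
\begin{itemize}
\item $A_0$, a fixed homotopy in $Z$ from the lift of $\gamma\times\{0\}$ to $\lambda_f$;
\item $A_1$, a geodesic homotopy in $Z$ from $\lambda_f$ to $\lambda_h$;
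\item $A_2$, a geodesic homotopy in $Z'$ from $h'(\gamma_\tau)$ to the lift of $\gamma\times\{t\}$.
\end{itemize}
Lift the result to $X$. This gives a singular wall. It is properly homotopic to the original wall, by a homotopy supported in a bounded neighborhood of the base. This last bound may depend on $u$.

\medskip
\noindent\textbf{Step 2: The line $\ell$ meets the base, or the image in $X$ of some $A_0$ or $A_1$.}
The line $\ell$ meets every bounded neighborhood of the base in a compact set. For type II this is because the base is compact. For type I it is because $u$ and $\gamma$ do not commute. Since $u$ crosses the wall, the mod 2 intersection number of $\ell$ with the original wall is $1$. The same is then true for the new wall.

Suppose the claim fails. The line $\ell$ also misses the parts of the wall over $\gamma\times[t,\infty)$. So the whole intersection number comes from the pieces $A_2$, whose boundaries miss $\ell$.

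Perturb $A_2$ to be transverse to the branch locus in $Z'$. At each point of $A_2$ lying over $\ell$, the map $Z'\to X$ is modeled on $\zeta\mapsto\zeta^2$ in a normal disc. Every such point therefore contributes $0$ mod $2$. This is a contradiction.

\medskip
\noindent\textbf{Step 3: The estimate.}
Let $w$ be an intersection point given by Step 2. It is within $1$ of the axis of $u$. So it suffices to show that $(x|w)_z$ is large when $z$ is far from the base.

\emph{Type I.} The point $w$ is at bounded distance from $\lambda_f$, or lies on a geodesic from $\lambda_f$ to $\lambda_h$. So $[x,w]$ lies in a bounded neighborhood of the union of the geodesics from $\lambda_f$ to $\LL$. Theorem \ref{ladder} gives the result.

\emph{Type II.} The base and the image of $A_0$ have bounded diameter. So we may assume that $w$ is the image of a point $\tilde w\in Z$ on $A_1$. Let $\tilde x$ be a point of $\lambda_f$ nearest to $\tilde w$. As for type I, Theorem \ref{ladder} shows that every point of $G_1o$ near $[\tilde x,\tilde w]$ is near $\lambda_f$. By the choice of $\tilde x$, it follows that for each $R$ the segment $[\tilde x,\tilde w]$ avoids the $R$-neighborhood of $G_1o$, apart from an initial piece whose length is bounded in terms of $R$.

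The branch locus of $Z$, and the region where the metric was changed, lie in a bounded neighborhood of $G_1o$. So, after an initial piece of bounded length, $[\tilde x,\tilde w]$ projects to a geodesic of $X$. This geodesic starts near the base and ends at $w$. Since $Z\to X$ changes lengths of paths by a factor at most $3$, the geodesic comes near $Go$ only at points near the base. The result follows.
\end{proof}

\section{Cannon--Thurston Maps for Closed Surface Groups}

\begin{theorem}\label{surface}
Let $\Gamma=\pi_1(S)$ be a subgroup of $G$ satisfying (W), with $X/\Gamma\cong S\times\R$. Fix a Lipschitz surface $f:\Hyp^2\to X$ and a point $y_0\in\Hyp^2$. Let $a,b\in\Gamma$ and $g\in G$. If $go$ is near $[ao,bo]$, then $go$ is near $f([ay_0,by_0])$.

In particular, $f$ extends continuously to a map $\Hyp^2\cup S^1\to\widehat X$.
\end{theorem}

\begin{proof}
Put $z=go$ and suppose $(ao|bo)_z\le R$. Apply Lemma \ref{axes} to the actions of $\Gamma$ on $X$ and $\Hyp^2$, obtaining $u\in\Gamma$ and the constant $C$. The axis $\ell\subset X$ of $u$ passes within $R+C$ of $z$. Its axis in $\Hyp^2$ contains a segment $I$ whose endpoints are within $C$ of $ay_0$ and $by_0$.

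Choose two simple closed geodesics that fill $S$. There is $D$ such that every geodesic segment of length $D$ in $\Hyp^2$ crosses a lift of one of them transversally. Put $T=R+C+3$, and take $T'$ from Proposition \ref{wall} for the two corresponding families of walls.

The set $f^{-1}(B(z,T'))$ has bounded diameter, so it meets a bounded number $n_0$ of these lifts. Discard them. The remaining lifts cross $I$ transversally at points $x_1,\dots,x_{m-1}$, which cut $I$ into pieces of length at most $(n_0+1)D$. The element $u$ crosses the corresponding walls. Put
\[
p_0=ao,\qquad p_j=f(x_j)\quad(0<j<m),\qquad p_m=bo .
\]
Consecutive points $p_j$ are a bounded distance apart, and all lie at bounded distance from $f([ay_0,by_0])$.

Suppose $z$ is sufficiently far from $f([ay_0,by_0])$. Then $(p_j|p_{j+1})_z\ge T$ for all $j$. For $0<j<m$, Proposition \ref{wall} gives $w_j\in\ell$ with $(p_j|w_j)_z\ge T$. For $j=0$ and $j=m$, a point of $\ell$ within $C$ of $p_j$ has the same property. Lemma \ref{sides} now gives $(ao|bo)_z\ge T-2>R$, a contradiction.

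Taking $g=1$ and using properness of $f$ gives Mitra's criterion, and hence the last statement.
\end{proof}

\noindent\textbf{Note:} When $G=\Gamma$, condition (W) is trivial and $N\cong S\times\R$ by (T). So the closed surface case of Theorem \ref{main}(2) is now proved, whatever parabolics are present. Neither (H) nor (F) was needed.

\begin{cor}\label{surfctl}
If $\Gamma$ is as in Theorem \ref{surface} and is geometrically finite on $Y$, then $\Gamma$ is controlled.
\end{cor}

\begin{proof}
Otherwise there are $a_n,b_n\in\Gamma$ and $g_n\in G$ such that $(a_no|b_no)_{g_no}$ is bounded and $(a_no'|b_no')_{g_no'}\to\infty$. By Theorem \ref{surface}, the $g_n$ lie in finitely many cosets $\Gamma g$. After translating and passing to a subsequence, we may assume that $g_n$ is constant, and that $a_n\to\zeta$ and $b_n\to\zeta'$ in $\partial\Gamma$.

Then $\zeta$ and $\zeta'$ have different images in $\partial X$ but the same image in $\partial Y$. By (F), they are the limits of $\alpha^{n}$ and $\alpha^{-n}$ for some $\alpha$ that is parabolic on $Y$. Such an $\alpha$ lies in a $\ZZ^2$ subgroup of $G$, so it is parabolic on $X$ too. Hence $\zeta$ and $\zeta'$ have the same image in $\partial X$, a contradiction.
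\end{proof}

\section{Generalisation I: Incompressible Boundary}

\begin{theorem}\label{incomp}
Let $H$ be a non-cyclic, freely indecomposable free factor of $G$, possibly $G$ itself. Then $H$ is controlled.
\end{theorem}

\begin{proof}
By Lemma \ref{cusp} we may assume that $H$ is not $\ZZ^2$. By (H), $H$ is geometrically finite on $Y$. So $X/H$ is the union of a compact core $M_H$ and product ends. The boundary of $M_H$ is incompressible. Let $\Gamma_1,\dots,\Gamma_r$ be the groups of its components.

If $\Gamma_j$ is not $\ZZ^2$, it satisfies (W) in $H$ by Lemma \ref{width}. It then satisfies (W) in $G$, because free factors are malnormal. By (H) it is geometrically finite on $Y$, and $X/\Gamma_j$ is the product of a closed surface with $\R$.

So by Lemma \ref{cusp}, Theorem \ref{surface} and Corollary \ref{surfctl}, every $\Gamma_j$ is controlled and has the following property:
\begin{itemize}
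\item[$(*)$] If $go$ is near a geodesic joining two points of $\Gamma_jo$, then $go$ is near $\Gamma_jo$.
\end{itemize}

Let $\hat d$ be the word metric on $H$ given by a finite generating set together with all the $\Gamma_j$. This is the electric metric. Fix $a,b\in H$ and put $\lambda=[ao',bo']\subset Y$. All constants below are independent of $a$ and $b$.

\medskip
\noindent\textbf{Step 1: An electric quasigeodesic along $\lambda$.}
We claim that there are a constant $C$, a finite set $F\subset H$, and elements $a=x_0,\dots,x_k=b$ of $H$ such that:
\begin{enumerate}
\item each $x_io'$ is within $C$ of $\lambda$;
\item each $x_i^{-1}x_{i+1}$ lies in some $F\Gamma_jF$;
\item $|i-i'|\le C\hat d(x_i,x_{i'})+C$ for all $i,i'$.
\end{enumerate}
(Compare \cite{KR}.)

The cusps of $Y/H$ all have rank two, and correspond to the torus groups among the $\Gamma_j$. Choose an invariant family of disjoint open horoballs for them, missing $Ho'$. Every point of the convex hull of $Ho'$ outside the horoballs is within some $C_0$ of $Ho'$.

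Let $\mathcal O$ be the graph with vertex set $\{x\in H:d(xo',\lambda)\le C_0\}$. Join $x$ to $x'$ if $x^{-1}x'$ lies in some $F\Gamma_jF$, where $F$ is a sufficiently large finite symmetric set. For $p\in\lambda$ define a vertex $r(p)$ as follows. If $p$ is outside the horoballs, choose $r(p)o'$ within $C_0$ of $p$. If $p$ is in a horoball, choose $r(p)o'$ within $C_0$ of the point where $\lambda$ enters that horoball.

Let $x,x'\in H$ with $\hat d(x,x')\le1$, and let $p,p'$ be the projections of $xo',x'o'$ to $\lambda$. We show that $r(p)$ and $r(p')$ are a bounded distance apart in $\mathcal O$. Either $d(p,p')$ is bounded, or $x$ and $x'$ lie in a common coset $x\Gamma_j$ and $[p,p']$ lies in a bounded neighborhood of $[xo',x'o']$.

If $[p,p']$ lies in one horoball, then $r(p)$ and $r(p')$ are equal or adjacent. Otherwise let $q,q'$ be the first and last points of $[p,p']$ outside the horoballs. The entry and exit points of $\lambda$ on a horoball are near the orbit of one coset of a torus group. So $r(p)$ is equal or adjacent to $r(q)$, and $r(p')$ to $r(q')$. Next, either $d(q,q')$ is bounded, or $q$ and $q'$ are both near $[xo',x'o']$. In the latter case they are near $x\Gamma_jo'$, since $\Gamma_j$ is geometrically finite and they are near $Ho'$. In both cases $r(q)$ and $r(q')$ are equal or adjacent.

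Thus projection followed by $r$ is a coarsely Lipschitz map $(H,\hat d)\to\mathcal O$. In the same way, it sends each vertex of $\mathcal O$ to an equal or adjacent vertex. So $\mathcal O$ is connected, and its metric is at most $C\hat d+C$. A geodesic from $a$ to $b$ in $\mathcal O$ gives the required $x_i$.

\medskip
\noindent\textbf{Step 2: A coarse map from $X$ to $(H,\hat d)$.}
Let $\widetilde M_H$ be the preimage of $M_H$ in $X$. We may assume that it contains $o$. Each component of $X\setminus\widetilde M_H$ has frontier at bounded distance from $x\Gamma_jo$, for some coset $x\Gamma_j$. Define $\pi:X\to H$ to be $x$ on that component. On $\widetilde M_H$, let $\pi$ pick an element of $H$ whose orbit point is nearest. Then $\pi$ is coarsely Lipschitz for $\hat d$.

A geodesic between two points of $x\Gamma_jo$ has $\pi$-image of bounded diameter. For its points in $\widetilde M_H$ this follows from $(*)$. Each of its other points lies in a complementary component whose frontier the geodesic meets. Hence each segment $\beta_i=[x_io,x_{i+1}o]$ has $\pi$-image of bounded diameter.

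\medskip
\noindent\textbf{Step 3: The geodesic $[ao,bo]$ lies in a bounded neighborhood of $\beta=\bigcup\beta_i$.}
Let $q\in[ao,bo]$ maximize the distance $D$ to $\beta$. Take $q_1,q_2\in[ao,bo]$ at distance $2D$ from $q$ on either side, using an endpoint if necessary. Take $e_1,e_2\in\beta$ nearest to them. Then $d(e_1,e_2)\le6D$. By Steps 1 and 2, the part of $\beta$ between $e_1$ and $e_2$ has at most $C_1(D+1)$ segments.

Together with $[q_1,e_1]$ and $[e_2,q_2]$, these segments form a piecewise geodesic path from $q_1$ to $q_2$ that stays at distance at least $D$ from $q$. By (\ref{thin}),
\[
D\le\log_2\bigl(C_1(D+1)+2\bigr)+1 .
\]
So $D$ is bounded.

\medskip
Now suppose $g\in G$ and $go$ is near $[ao,bo]$. By Step 3, $go$ is near some $\beta_i$. Since the $\Gamma_j$ are controlled, $go'$ is near $[x_io',x_{i+1}o']$. This segment lies within $C$ of $\lambda$.
\end{proof}

\section{Generalisation II: Compressible Boundary}

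\subsection{Choice of the Link}

\begin{lemma}\label{link}
After a small perturbation of the metric on a compact set, $N$ contains an embedded geodesic link $\Delta$ such that the group of each component of $\partial M$ injects into $\pi_1(N,\Delta)$. Here $M$ is enlarged to contain $\Delta$ in its interior.
\end{lemma}

\begin{proof}
Let $t\in G$ be loxodromic, and let $a_1,\dots,a_k$ generate $G$. Since $G$ is discrete and torsion-free, no element sends the attracting fixed point of $t$ to its repelling fixed point. So for large $n$ the generators $s_0=t$ and $s_i=t^na_it^n$, and the products $s_is_j$ for $i<j$, are all loxodromic. Their axes follow translates of the axis of $t$ for a length that tends to infinity with $n$. Let $\Delta_1$ be the collection of their primitive closed geodesics.

Repeat the construction with an element $t$ whose closed geodesic is not in $\Delta_1$. Distinct closed geodesics follow each other only for a bounded length. So for large $n$ we get a collection $\Delta_2$ with no member in common with $\Delta_1$. Use Lemma \ref{cone}(1) to make $\Delta=\Delta_1\cup\Delta_2$ an embedded geodesic link.

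A compressing disc of $M$ gives an action of $G$ on a tree without a global fixed point. If the disc missed $\Delta_1$, all the $s_i$ and $s_is_j$ would be elliptic. By Serre's lemma $G$ would then fix a point. So every compressing disc meets $\Delta_1$, and likewise $\Delta_2$.

Now suppose a boundary group does not inject. The loop theorem for good 3-orbifolds \cite[Chapter 3]{BMP} gives a compressing disc of $M$ that meets $\Delta$ at most once. This is a contradiction.
\end{proof}

The perturbation changes $X$ by an equivariant bi-Lipschitz map, which does not affect control. So walls of type II are available for every compressing disc.

\subsection{Proof of the Theorem}

\begin{prop}\label{ctl}
$G$ is controlled.
\end{prop}

\begin{proof}
Choose finitely many disjoint compressing discs that cut $M$ into balls and pieces with incompressible boundary. The groups $H_i$ of the pieces are trivial or as in Theorem \ref{incomp}, so they are controlled. The walls of type II defined by the discs are disjoint. We may assume they miss $Go$. We regard them as lying in both $X$ and $Y$, and fix one reference wall for each disc.

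By equivariance it suffices to treat $g=1$. Let $a,b\in G$ with $(ao|bo)_o\le R$, and put $\lambda=[ao',bo']$. Apply Lemma \ref{axes} to the actions of $G$ on $X$ and $Y$, obtaining $u$ and $C$. Let $\ell\subset X$ be the axis of $u$. It passes within $R+C$ of $o$.

Let $W_1,\dots,W_{m-1}$ be the walls separating $ao$ from $bo$, in order. Choose $d_j\in G$ carrying a reference wall to $W_j$, and put $d_0=a$ and $d_m=b$. Consecutive walls bound a common complementary region. So there is a fixed finite set $F$ such that each $d_j^{-1}d_{j+1}$ lies in some $FH_iF$.

Let $\Omega\subset Y$ be the closed convex hull of $Go'$. The quotient $\Omega/G$ is compact apart from its rank two cusps, and the walls avoid the corresponding ends of $N$. So there is a constant $C'$ such that $W_j\cap\Omega$ lies within $C'$ of $d_jo'$. This has two consequences.
\begin{enumerate}
\item Each $d_jo'$ is within $C'$ of $\lambda$, because $\lambda\subset\Omega$ meets $W_j$.
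\item If $d_jo'$ is farther than $C+3C'$ from both $ao'$ and $bo'$, then $u$ crosses $W_j$. To see this, let $a',b'$ be points on the $Y$-axis of $u$ within $C$ of $ao',bo'$. The wall $W_j$ misses $[ao',a']$ and $[bo',b']$, so it separates $a'$ from $b'$. It meets the axis only between these two points. So it separates the two ends of the axis, and hence separates $u^no'$ from $u^{-n}o'$ for large $n$.
\end{enumerate}

Put $T=R+C+3$ and $p_j=d_jo$. Suppose that $\lambda$ is sufficiently far from $o'$. By (1), every segment $[d_jo',d_{j+1}o']$ is far from $o'$. Since the $H_i$ are controlled, $(p_j|p_{j+1})_o\ge T$ for all $j$. Moreover, every $p_j$ is far from $o$.

If $u$ crosses $W_j$, then $p_j$ is at bounded distance from the base of $W_j$, and Proposition \ref{wall} gives $w_j\in\ell$ with $(p_j|w_j)_o\ge T$. For every other $j$, the point $p_j$ is at bounded distance from $ao$ or $bo$, by (2). It is then at bounded distance from $\ell$, and the nearest point of $\ell$ serves as $w_j$.

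Lemma \ref{sides} gives $(ao|bo)_o\ge T-2>R$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a finitely generated, torsion-free, non-elementary discrete group of orientation-preserving isometries of a pinched Hadamard 3-manifold $X$.
\begin{enumerate}
\item The orbit map $g\mapsto go$ extends continuously to a map from the Floyd completion of $G$ to $\widehat X$.
\item If $G$ is hyperbolic, it extends continuously to $G\cup\partial G$.
\item Let $\rho$ realize $G$ as a geometrically finite Kleinian group, all of whose parabolic elements are parabolic on $X$, and let $o'\in\Hyp^3$. Then $\rho(g)o'\mapsto go$ extends continuously to the limit set of $\rho(G)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{ctl} and Mitra's criterion, the map $go'\mapsto go$ extends continuously to the limit set of $G$ in $\partial Y$. Composing with Floyd's map gives (1).

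If $G$ is hyperbolic, it has no $\ZZ^2$ subgroup. The action on $Y$ is then convex cocompact, and its limit set is $\partial G$. This gives (2).

For (3), apply (F) to $\rho$. The closure of $\rho(G)o'$ is the quotient of the Floyd completion of the group that identifies the limits of $\alpha^n$ and $\alpha^{-n}$, for each rank one parabolic $\rho(\alpha)$. Each such $\alpha$ is parabolic on $X$, so the map in (1) also identifies these two limits. It therefore descends to the quotient.
\end{proof}

\begin{cor}\label{lc}
The limit set of $G$ in $\partial X$ is locally connected in each of the following cases:
\begin{enumerate}
\item $G$ is the group of a finite area hyperbolic surface, and its peripheral elements are parabolic;
\item $G$ is freely indecomposable;
\item $G$ is the group of a pared manifold with incompressible boundary, and its paring locus is parabolic.
\end{enumerate}
\end{cor}

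\begin{proof}
If $N$ is compact, the limit set is a sphere. Otherwise, in each case there is a representation $\rho$ as in Theorem \ref{main}(3) whose limit set is connected. In case (1) take a Fuchsian representation. In case (2) take the action on $Y$. In case (3) take Thurston's hyperbolization of the pared manifold \cite{Mo}.

A connected limit set of a geometrically finite Kleinian group is locally connected \cite{AM}. The limit set of $G$ in $\partial X$ is a continuous image of this locally connected continuum, and so is locally connected.
\end{proof}

\section{Remaining Problems}

\noindent\textbf{Problem 1:} Can the lower curvature bound be removed? The proof uses it for packing estimates, for the Margulis lemma and for tameness. We have neither a proof nor a counterexample when one assumes only that the curvature is at most $-1$.

\smallskip
\noindent\textbf{Problem 2:} What is the least dimension in which Theorem \ref{main} fails? By the theorem it is at least $4$, and by \cite{Du,Ra} it is finite.

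\smallskip
\noindent\textbf{Problem 3:} Is every connected limit set locally connected in variable curvature? This is known for $X=\Hyp^3$ \cite{Mj2}. Theorem \ref{main} provides the Cannon--Thurston map in all cases, but Corollary \ref{lc} does not cover connected limit sets of manifolds whose boundary is compressible away from the cusps.

\end{document}
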